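# The Deligne–Simpson Problem for $q$-Difference Systems and $q$-Heun Operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which local data occur for irreducible Fuchsian $q$-difference systems, in every rank and for arbitrary exponents and Jordan forms. The criterion uses the root system of an H-shaped diagram, with parameters on the elliptic curve $\mathbb C^*/q^{\mathbb Z}$. The $q$-Heun operator and its variants are the tool that excludes the exceptional cases.

## 1 Introduction

A Fuchsian $q$-difference system of rank $m$ is an equation
$$Y(qx)=A(x)Y(x),\qquad 0<|q|<1,\tag{1.1}$$
where $A\in GL_m(\mathbb C(x))$ is a *Fuchsian matrix*, that is, it is holomorphic and invertible at $0$ and $\infty$. The system is *irreducible* if no gauge transformation in $GL_m(\mathbb C(x))$ makes it block triangular. We ask which local data occur for irreducible systems.

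For differential equations this is the Deligne–Simpson problem. Crawley-Boevey conjectured an answer in terms of a star-shaped root system [7]. Sufficiency was proved by Crawley-Boevey and Shaw [9], and necessity by Crawley-Boevey and Hubery [8] and by Shu [21].

For $q$-difference systems, Sakai and Yamaguchi [19] introduced spectral types and the $q$-middle convolution; see also [1, 2]. Takemura [22] used kernel functions to transform the $q$-Heun equation and its variants, which have one accessory parameter. Rains [16] translated difference equations into sheaves on rational surfaces and decided when an integral spectral curve exists, which settles a commutative relaxation of our question. He treated moduli spaces and rigid equations by noncommutative geometry in [17]. As far as we know, no general existence criterion for irreducible systems has been given. A subsystem need not come from a constant subspace, so non-generic exponents cause difficulties that the relaxation does not see.

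In this paper we give such a criterion. A *Jordan type* over a multiplicative abelian group $\Gamma$ is a finitely supported map $J$ from $\Gamma$ to partitions. Put $|J|=\sum|J(z)|$ and $\det J=\prod z^{|J(z)|}$. A *datum* is a quadruple $(J_1,J_2,J_3,J_4)$ with $|J_1|=|J_2|=m$, $|J_3|=|J_4|=n$ and $(m,n)\ne(0,0)$.

Set $E=\mathbb C^*/q^{\mathbb Z}$. After a gauge transformation, distinct eigenvalues of $A(0)$ remain distinct in $E$, and likewise for $A(\infty)$. For $s=0,\infty$, let $Y_s$ be the solution of $Y_s(qx)A(s)=A(x)Y_s(x)$ that is holomorphic at $s$ with $Y_s(s)=I$. The *local datum* of (1.1) is the following gauge-invariant datum over $E$:

- $J_1$ and $J_2$ are the Jordan types of $A(0)$ and $A(\infty)$;
- $J_3(z)$ and $J_4(z)$ list the orders of the poles and of the zeros in the Smith–McMillan form at $z$ of the connection matrix $Y_0^{-1}Y_\infty$.

A *marking* $\xi$ of a datum consists of four nonempty sequences $\xi_i=(\xi_{i1},\dots,\xi_{iN_i})$ in $\Gamma$, such that each $z$ occurs in $\xi_i$ at least as often as the largest part of $J_i(z)$. If $\xi_{ij}$ is the $k$-th occurrence of $z$, let $m_{ij}$ be the number of parts $\ge k$ of $J_i(z)$. The pair $(\xi,\alpha)$ with $\alpha=(m,n;m_{ij})$ determines the datum. The *vector* $\alpha$ lies in the lattice $L$ of integer vectors with $\sum_jm_{1j}=\sum_jm_{2j}=m$ and $\sum_jm_{3j}=\sum_jm_{4j}=n$. On $L$ define
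$$\alpha\cdot\alpha'=mn'+m'n-\sum m_{ij}m'_{ij},\qquad p(\alpha)=1+\frac{\alpha^2}{2},\qquad \xi^\alpha=\frac{\prod_j\xi_{1j}^{m_{1j}}\prod_j\xi_{3j}^{m_{3j}}}{\prod_j\xi_{2j}^{m_{2j}}\prod_j\xi_{4j}^{m_{4j}}}.$$
This form is even, and it is the restriction of a nondegenerate form with exactly one positive direction.

The *simple roots* are the following basis vectors, given by their nonzero entries:
$$\rho:\ m=m_{11}=m_{21}=1,\qquad \rho':\ n=m_{31}=m_{41}=1,\qquad \varepsilon_{ij}:\ m_{ij}=-1,\ m_{i,j+1}=1.$$
Their Gram matrix is minus the Cartan matrix of the diagram
$$\begin{array}{c}\cdots-\varepsilon_{12}-\varepsilon_{11}-\rho-\varepsilon_{21}-\varepsilon_{22}-\cdots\\ |\\ \cdots-\varepsilon_{32}-\varepsilon_{31}-\rho'-\varepsilon_{41}-\varepsilon_{42}-\cdots\end{array}$$
Let $R_\xi$ be the set of positive roots $\beta$ of this Kac–Moody root system [11] with $\xi^\beta=1$. Let $\Sigma_\xi$ be the set of $\alpha\in R_\xi$ such that $p(\alpha)>\sum p(\beta_t)$ whenever $\alpha=\beta_1+\dots+\beta_s$ with $s\ge2$ and $\beta_t\in R_\xi$.

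**Theorem 1.1.** *Let $(\xi,\alpha)$ be a marked datum over $E$ with $m\ge1$. It is the local datum of an irreducible Fuchsian $q$-difference system if and only if $\alpha\in\Sigma_\xi$. The gauge classes of such systems then depend on $2p(\alpha)$ parameters.*

The proof includes an analogue of Katz's algorithm.

**Corollary 1.2.** *An irreducible Fuchsian system is determined up to gauge equivalence by its local datum if and only if $\alpha$ is a real root. Every such system is reduced to rank one by the twists and swaps of Section 2.*

Section 2 constructs the reflections, and Section 3 treats spectral curves. Section 4 proves sufficiency. Section 5 reduces necessity to two exceptional cases, which Section 6 excludes by means of operators of $q$-Heun type. Section 7 lists remaining questions.

## 2 Monodromy data and reflections

Call a vector bundle on $E$ *flat* if it is semistable of degree zero. Flat bundles and torsion sheaves are both classified by Jordan types over $E$ [3]. The bundle whose sections satisfy $u(qx)=gu(x)$ has the Jordan type of the matrix $g$, and $g=z$ gives $\mathcal O([z]-[1])$.

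A *triple* consists of flat bundles $F_1,F_2$ and an identification of their spaces of meromorphic sections. The system (1.1) gives a triple: $F_1$ and $F_2$ consist of the meromorphic solutions which, along a $q$-orbit, are holomorphic near $0$ and near $\infty$ respectively. By the Riemann–Hilbert correspondence of Birkhoff and Sauloy [20], this is an equivalence of abelian categories between Fuchsian systems and triples. With $G=F_1+F_2$, the local datum consists of the Jordan types of
$$F_1,\quad F_2,\quad G/F_1,\quad G/F_2.\tag{2.1}$$
Our problem therefore depends only on $E$, and we may change $q$.

**Lemma 2.1.** *Suppose that $\gamma\in L$ and $\xi^\gamma=1$ in $E$. There are an isomorphism $E\cong\mathbb C^*/\tilde q^{\mathbb Z}$ and lifts $z\mapsto\tilde z\in\mathbb C^*$ of the points occurring in $\xi$ such that $\tilde\xi^\gamma=1$.*

*Proof.* Write $\xi^\gamma=\prod z^{n_z}$ over distinct points. We may assume that $d=\gcd(n_z)\neq0$. The torsion point $\prod z^{n_z/d}$ of $E=\mathbb C/\Lambda$ is represented by a rational multiple of a primitive period $\omega$. In the uniformization $u\mapsto e^{2\pi iu/\omega}$ it lifts to a $d$-th root of unity $\zeta$. Since the $n_z/d$ are coprime, we can choose lifts with $\prod\tilde z^{n_z/d}=\zeta$. ∎

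A Fuchsian matrix has its own datum over $\mathbb C^*$, formed from $A(0)$, $A(\infty)$, the poles of $A$ and the zeros of $A$. Suppose that this datum is $(\tilde\xi,\alpha)$. Then each $\tilde q$-orbit contains at most one point where $A$ has a pole or zero, so the $\tilde q$-difference system has local datum $(\xi,\alpha)$.

We use two operations on data. The *swap* reverses the order of $J_1,\dots,J_4$. To define the *twist*, assume that $m\ge1$ and that, for each $z$, $J_3(z)$ and $J_4(z)$ together have at most $m$ parts. The *exponents* at $z$ are $m$ integers: the parts of $J_4(z)$, the negatives of the parts of $J_3(z)$, and zeros. The twist by $a\ne b$ adds $1$ to the exponents at $a$, subtracts $1$ from those at $b$, and multiplies the points of $J_1$ by $a/b$. This is the effect of multiplying $A(x)$ by $(x-a)/(x-b)$.

A set $\mathcal P$ of data is *closed* if:

- its members satisfy $\det J_1\det J_3=\det J_2\det J_4$;
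- it is stable under the swap;
- all twists of members with $m\ge1$ are defined and belong to $\mathcal P$;
- its members with $m=0$ are exactly the data with $n=1$ and $J_3=J_4$.

A *frame* is a coherent sheaf $G$ on $E$ with two flat subsheaves $F_1,F_2$, possibly zero, whose quotients are torsion. Its datum is (2.1). This is the Fuchsian case of the doubly filtered sheaves of Kontsevich and Soibelman. A sequence of frames is exact if it is exact on $G$, $F_1$ and $F_2$. A nonzero frame is *simple* if it is not an extension of nonzero frames.

**Proposition 2.2.** *The data of simple frames form a closed set. Its members with $m\ge1$ are the local data of irreducible Fuchsian systems.*

*Proof.* The determinant relation follows by computing $\det G$ in two ways. Frames with $m=0$ are torsion sheaves, and the simple ones have length one.

Let a frame with $m\ge1$ be simple. The subframes $(G_{\rm tors},0,0)$ and $(F_1+F_2,F_1,F_2)$ show that $G$ is torsion-free and equals $F_1+F_2$. Thus the frame comes from a triple. A frame coming from a triple has no nonzero subframe or quotient of rank zero, and its subframes correspond to subtriples by saturation. So it is simple exactly when the triple is. Replacing $F_1$ by $F_1([a]-[b])$ realizes the twist.

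Compose the Fourier–Mukai transform [14] with the derived dual and the inversion of $E$. This gives an anti-autoequivalence $\dagger$ of $D^b(E)$ exchanging $\mathcal O([z]-[1])$ with the skyscraper sheaf at $z$. It exchanges flat bundles and torsion sheaves and preserves their Jordan types. The exact sequences $0\to(G/F_i)^\dagger\to G^\dagger\to F_i^\dagger\to0$ show that $\dagger$ is an exact anti-autoequivalence of frames. It turns the datum into $(J_3,J_4,J_1,J_2)$. Exchanging the two subsheaves then gives the swap. ∎

For a simple root $\varepsilon$, put $s_\varepsilon\beta=\beta+(\beta\cdot\varepsilon)\varepsilon$. Note that
$$\alpha\cdot\varepsilon_{ij}=m_{ij}-m_{i,j+1},\qquad\alpha\cdot\rho=n-m_{11}-m_{21},\qquad\alpha\cdot\rho'=m-m_{31}-m_{41}.\tag{2.2}$$
Call $\varepsilon$ *admissible* if $\xi^\varepsilon\ne1$, and then define $\xi'$ as follows. For $\varepsilon_{ij}$, exchange $\xi_{ij}$ and $\xi_{i,j+1}$. For $\rho'$, multiply $\xi_1$ by $\xi_{31}/\xi_{41}$ and exchange $\xi_{31}$ and $\xi_{41}$. For $\rho$, conjugate the last rule by the swap.

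These operations are involutions and satisfy $\xi'^{\,s_\varepsilon\beta}=\xi^\beta$. Since $s_\varepsilon$ permutes the positive roots other than $\varepsilon$, it maps $R_\xi$ onto $R_{\xi'}$ and $\Sigma_\xi$ onto $\Sigma_{\xi'}$.

Let $\mathcal P$ be closed. We write $(\xi,\alpha)\in\mathcal P$ for a marked member.

**Lemma 2.3.** *Let $(\xi,\alpha)\in\mathcal P$.*

*(i) If $\varepsilon$ is admissible, then $(\xi',s_\varepsilon\alpha)\in\mathcal P$, provided that $m\ge1$ when $\varepsilon=\rho'$ and $n\ge1$ when $\varepsilon=\rho$.*

*(ii) If $\varepsilon$ is not admissible and $\alpha\ne\varepsilon$, then $\alpha\cdot\varepsilon\ge0$.*

*Proof.* For $\varepsilon_{ij}$, both claims follow from the definition of a marking. By the swap, it remains to treat $\rho'$. The twist by $(\xi_{31},\xi_{41})$ is marked by $\xi'$. It has $m'_{31}=m-m_{41}$ and $m'_{41}=m-m_{31}$, with the other multiplicities unchanged. This proves (i).

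Now let $\xi_{31}=\xi_{41}$. If $m\ge1$, the bound on the number of parts gives $m_{31}+m_{41}\le m$. If $m=0$ and $\alpha\neq\rho'$, then $m_{31}=m_{41}=0$. ∎

Let $\mathcal F$ be the set of nonzero nonnegative combinations $\alpha$ of simple roots with $\alpha\cdot\varepsilon\ge0$ for all $\varepsilon$. By (2.2), its elements have $mn>0$ and connected support, so they are imaginary roots [11, Chapter 5].

**Proposition 2.4.** *(a) Admissible reflections carry any $(\xi,\alpha)\in\mathcal P$, within $\mathcal P$, to a pair with vector in $\mathcal F\cup\{\rho,\rho'\}$. Hence $\alpha\in R_\xi$, and $\alpha\in\Sigma_\xi$ if $\alpha$ is real.*

*(b) If $(\xi,\alpha)\in\mathcal P$ and $\alpha$ is imaginary, then $\alpha\cdot\beta\ge0$ for all $\beta\in R_\xi$.*

*(c) If $\mathcal P$ contains all pairs with $\alpha\in\Sigma_\xi\cap\mathcal F$, it contains all pairs with $\alpha\in\Sigma_\xi$ and $(m,n)\ne(0,0)$.*

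*Proof.* For (a) and (c), use induction on the height of $\alpha$. If $\alpha\notin\mathcal F\cup\{\rho,\rho'\}$, choose $\varepsilon$ with $\alpha\cdot\varepsilon<0$. When $mn=0$, the vector $\alpha$ is a root of type $A$, and we take $\varepsilon=\varepsilon_{ij}$. In (a), $\varepsilon$ is admissible by Lemma 2.3(ii). In (c), it is admissible because otherwise $\alpha=s_\varepsilon\alpha+k\varepsilon$ would contradict $\alpha\in\Sigma_\xi$. Lemma 2.3(i) completes both inductions.

For (b), use induction on the height of $\beta$, for all pairs at once. The claim is clear if $\beta\in\mathcal F$, and it is Lemma 2.3(ii) if $\beta$ is simple. Otherwise choose $\varepsilon$ with $\beta\cdot\varepsilon<0$. If $\varepsilon$ is admissible, reflect both vectors. If it is not, use $\beta=s_\varepsilon\beta+k\varepsilon$ with $s_\varepsilon\beta,\varepsilon\in R_\xi$. ∎

## 3 Spectral curves

Here $\Gamma=\mathbb C^*$. This material is close to [10, 16]; we prove the form that we need.

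A *spectral curve* is an integral curve in $\mathbb P^1\times\mathbb P^1$ avoiding $\{0,\infty\}^2$. Its datum is computed on the normalization. The types $J_1,J_2$ describe multiplication by $y$ on the zero and polar schemes of $x$. The types $J_3,J_4$ describe multiplication by $x$ on the polar and zero schemes of $y$.

If $m\ge1$, choose a line bundle on the normalization with $H^0=H^1=0$. Its direct image under $x$ is $\mathcal O(-1)^m$, and multiplication by $y$ is a Fuchsian matrix with the same datum. The maps $(x,y)\mapsto(y,x)$ and $(x,y)\mapsto\bigl(x,y\frac{x-a}{x-b}\bigr)$ realize the swap and the twists. So the data of spectral curves form a closed set.

Let $Q_1,\dots,Q_4$ be the lines $x=0$, $x=\infty$, $y=\infty$, $y=0$, and keep these names for strict transforms. For $j=1,\dots,N_i$ in turn, blow up the point of $Q_i$ with coordinate $\xi_{ij}$. This gives a surface $X=X_\xi$ with total exceptional classes $e_{ij}$ and anticanonical divisor $Q=\sum Q_i$. The map
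$$\alpha\mapsto m[y=\mathrm{const}]+n[x=\mathrm{const}]-\sum m_{ij}e_{ij}$$
identifies $L$ isometrically with the orthogonal complement of the $Q_i$. Gluing at the four nodes shows that $\mathcal O(\alpha)|_Q$ is trivial exactly when $\xi^\alpha=1$.

The ideal $(x,(y-z)^k)$ pulls back to the ideal of the sum of the first $k$ classes $e_{1j}$ with $\xi_{1j}=z$, and similarly on the other lines. Hence, if the strict transform of a spectral curve misses $Q$, then $\xi$ marks its datum and its class is its vector. The other integral curves missing $Q$ are exceptional, of class $\varepsilon_{ij}+\dots+\varepsilon_{ik}$. By Proposition 2.4(a),
$$\text{every integral curve in }X\text{ missing }Q\text{ has its class in }R_\xi.\tag{3.1}$$

Call $\gamma\in\mathcal F$ *balanced* if $\gamma^2=0$. Then $\gamma\cdot\varepsilon=0$ on the support of $\gamma$. By (2.2), its $i$-th sequence of multiplicities consists of $w_i$ copies of some $c_i>0$ followed by zeros. Its first two entries $m_0,n_0$ satisfy
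$$m_0=c_1w_1=c_2w_2=c_3+c_4,\qquad n_0=c_3w_3=c_4w_4=c_1+c_2.\tag{3.2}$$
The support is an affine Dynkin diagram, and $\gamma$ is a multiple of its primitive imaginary root $\delta$. If $N_i=w_i$ for all $i$, then $\gamma$ is the class of $\sum c_iQ_i$.

**Lemma 3.1.** *Suppose that $N_i=w_i$, that $\xi^\delta$ has order $l$, and that $\gamma=l\delta$. Then $H^0(X,\sum c_iQ_i)$ contains nonconstant functions. Each of them is a morphism $X\to\mathbb P^1$ with polar divisor $\sum c_iQ_i$.*

*Proof.* We have $\chi(\gamma)=1$ and $H^2(\gamma)=H^2(\gamma-Q)=0$. So $H^1(\gamma)$ surjects onto $H^1(\mathcal O_Q)\ne0$, and $h^0(\gamma)\ge2$.

Let $P\le\sum c_iQ_i$ be the polar divisor of a nonconstant function. A general level curve contains no $Q_i$, so $P\cdot Q_i\ge0$. Since $P\cdot\gamma=0$, all these numbers vanish and the level curve misses $Q$. Thus the function is a morphism, $P\in L$ and $\xi^P=1$. As $P^2=P\cdot\gamma=0$, the Hodge index theorem makes $P$ a multiple of $\delta$. Therefore $P=\sum c_iQ_i$. ∎

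**Proposition 3.2.** *If $\alpha\in\Sigma_\xi\cap\mathcal F$, there is a Fuchsian matrix with datum $(\xi,\alpha)$.*

*Proof.* We first show that the members of $|\alpha|$ missing $Q$ form a family of dimension at least $p(\alpha)$. If $\alpha^2=0$, delete the entries of $\xi$ of multiplicity zero. The condition $\alpha\in\Sigma_\xi$ forces $\alpha=l\delta$ with $l$ the order of $\xi^\delta$, so Lemma 3.1 applies.

Let $\alpha^2>0$. Then $\alpha$ is effective by Riemann–Roch, and we claim that it is nef. By adjunction, an integral curve $C$ with $\alpha\cdot C<0$ is either a $(-2)$-curve missing $Q$ or a $(-1)$-curve.

In the first case, its class is a real root $\beta\in R_\xi$, and $\alpha=s_\beta\alpha+k\beta$ contradicts $\alpha\in\Sigma_\xi$. In the second case, pass to the surface with all $\xi_{ij}=1$. There the class of $C$ is still effective by Riemann–Roch. All simple roots are integral curves on that surface, so $\alpha\in\mathcal F$ is nef on it. This contradicts $\alpha\cdot C<0$.

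Since $\alpha$ is nef and $\alpha^2>0$, Ramanujam's vanishing theorem [15] gives $H^1(\alpha-Q)=0$. So $H^0(\alpha)\to H^0(\mathcal O_Q)$ is onto and $h^0(\alpha)=p(\alpha)+1$, as required.

An integral curve $C$ of class $\beta$ missing $Q$ has $\mathcal O_C(C)=\omega_C$, so $\dim|\beta|=p(\beta)$. By (3.1) and the definition of $\Sigma_\xi$, the non-integral members of our family have dimension less than $p(\alpha)$. An integral member gives the required matrix. ∎

## 4 Existence of irreducible systems

Fix $\xi$ over $E$, and put $\Delta=\sum_j[\xi_{4j}]$ and $d=N_4$. A triple $M$ marked by $\xi$ is an exact sequence
$$0\to M_1\to M_2\to M_3\to0,\qquad M_1=F_1,\quad M_2=F_2(\Delta),$$
with $M_3$ torsion. Its subquotients are also marked by $\xi$. The columns of the partition of $M_3$ at $z$ are the numbers $m-m_{4j}$ with $\xi_{4j}=z$, in reverse order, followed by the $m_{3j}$ with $\xi_{3j}=z$. Writing $\hom=\dim\operatorname{Hom}$, we obtain
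$$\sum_{i=1}^3\hom(M_i,M_i')=dmm'-\alpha\cdot\alpha'.\tag{4.1}$$

**Lemma 4.1.** *The vector of $M$, minus the sum of the vectors of its composition factors, lies in $\mathbb NR_\xi$.*

*Proof.* For torsion modules $B$ over $\mathbb C[[t]]$, the length of $B/t^kB$ is subadditive in extensions. So the columns of an extension arise from the sums of the columns of its two ends by moving units from a column to the next. The same holds for flat bundles. Apply this to $M_1,M_2,M_3$. Each move adds an element of $R_\xi$: either the root joining consecutive occurrences of $z$ in some $\xi_i$, or the root with $(m,n)=(0,1)$ joining its first occurrences in $\xi_3$ and $\xi_4$. ∎

We take $\operatorname{Ext}^1(M,M')$ in the category of morphisms of sheaves.

**Lemma 4.2.** *The map $\mathrm{res}:\operatorname{Ext}^1(M,M')\to\bigoplus_{i=1}^3\operatorname{Ext}^1(M_i,M_i')$ satisfies*
$$\dim\operatorname{coker}=\hom(M',M),\qquad\dim\ker=\alpha\cdot\alpha'+\hom(M,M')+\hom(M',M).$$

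*Proof.* Since $\operatorname{Ext}^1(M_1,M_2')=0$, the standard sequence reads
$$0\to\operatorname{Hom}(M,M')\to\bigoplus_{i=1,2}\operatorname{Hom}(M_i,M_i')\to\operatorname{Hom}(M_1,M_2')\to\operatorname{Ext}^1(M,M')\to\bigoplus_{i=1,2}\operatorname{Ext}^1(M_i,M_i')\to0.$$
We have $\dim\operatorname{Ext}^1(M_i,M_i')=\hom(M_i,M_i')$ and $\hom(M_1,M_2')=dmm'$. So (4.1) gives $\dim\ker-\dim\operatorname{coker}=\alpha\cdot\alpha'+\hom(M,M')$.

Put $\mathcal N=\mathcal Hom(M_1,M_1')+\mathcal Hom(M_2,M_2')$ inside $\mathcal Hom(M_1,M_2')$. The quotient is $\mathcal Ext^1(M_3,M_3')$, so the cokernel of res is $H^1(\mathcal N)$. Its Serre dual is $H^0(\mathcal N^\vee)=\operatorname{Hom}(M',M)$. ∎

The triples with vector $\alpha$ form the stack $[Z/(\operatorname{Aut}M_1\times\operatorname{Aut}M_2)]$, where $Z\subset\operatorname{Hom}(M_1,M_2)$ consists of the injections with cokernel isomorphic to $M_3$. Dimensions of families below are stack dimensions.

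**Lemma 4.3.** *If this stack is nonempty, every component has dimension at least $\alpha^2+1$. The simple triples in it form a family of dimension at most $\alpha^2+1$.*

*Proof.* The versal deformation space of $M_3$ is smooth of dimension $\hom(M_3,M_3)$. The deformations with fixed determinant form a smooth hypersurface in it, because the trace is nonzero. Cokernels of nearby injections lie in this hypersurface. Thus $Z$ has codimension at most $\hom(M_3,M_3)-1$, and (4.1) gives the first claim.

Tangent vectors to $Z$ map to zero in $\operatorname{Ext}^1(M_3,M_3)$. At a simple triple, $\operatorname{Hom}(M_1,M_2)\to\operatorname{Ext}^1(M_3,M_3)$ has corank one by Lemma 4.2. This gives the second claim. ∎

The next count adapts Crawley-Boevey's method of top types [6].

**Proposition 4.4.** *Let $U_1,\dots,U_r$ be non-isomorphic simple triples with vectors $\beta_j$. The triples with vector $\alpha$ whose set of composition factors is $\{U_j\}$ form a family of dimension at most $\alpha^2/2-\sum p(\beta_j)$.*

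*Proof.* First fix $M'$ and $M''=U^k$, where $U$ is simple with vector $\beta$. Consider extensions $0\to M'\to M\to M''\to0$ for which $M$ has vector $\alpha$ and $\hom(M,U)=k$. Put $k'=\hom(M',U)$.

For a torsion sheaf $B$, write $e(B)=\hom(B,B)$. The subsheaves of $B$ with type $B'$ and quotient type $B''$ form a variety of dimension at most $\frac12(e(B)-e(B')-e(B''))$. This is the degree bound for Hall polynomials [12, II (4.3)]. Counting exact sequences in two ways, we find that the classes in $\operatorname{Ext}^1(B'',B')$ with middle term $B$ have dimension at most
$$\hom(B'',B')+\tfrac12\bigl(e(B')+e(B'')-e(B)\bigr).$$
The same holds for flat bundles, by $\dagger$. Let $\mathcal Y\subset\bigoplus\operatorname{Ext}^1(M_i'',M_i')$ be the set of classes with the prescribed middle terms. By (4.1),
$$\dim\mathcal Y\le\tfrac12(\alpha^2-\alpha'^2-\alpha''^2)-\alpha'\cdot\alpha''.$$
Add $\dim\ker\mathrm{res}$, and subtract $\hom(M'',M')+k^2$ for automorphisms. Passing from $M'$ to $M$ therefore raises the dimension by at most
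$$\tfrac12(\alpha^2-\alpha'^2)-k^2p(\beta)+kk'.\tag{4.2}$$

If $p(\beta)=0$, the term $kk'$ can be omitted, as follows. The condition $\hom(M,U)=k$ defines the open set $\Omega$ of classes $e$ for which $f\mapsto f\circ e$ is injective on $\operatorname{Hom}(M',M'')$. The group $\prod\operatorname{Aut}M_i''$ preserves $\mathcal Y$. We claim that $(g,e)\mapsto\mathrm{res}(e)g$ is a submersion on $\prod\operatorname{Aut}M_i''\times\Omega$.

By Serre duality, covectors on the target are tuples $f_i\in\operatorname{Hom}(M_i',M_i'')$, paired by $\operatorname{tr}f_1e_1-\operatorname{tr}f_2e_2+\operatorname{tr}f_3e_3$. Morphisms $f:M'\to M''$ annihilate the image of res, by additivity of the trace. By Lemma 4.2, they form its whole annihilator. If $f$ also annihilates the group directions, then every $f_ie_i$ is zero. Lemma 4.2 shows that res is injective on $\operatorname{Ext}^1(M'',M'')$, since $\beta^2=-2$. So $f\circ e=0$, and $f=0$. This proves the claim.

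Hence $\Omega\cap\mathrm{res}^{-1}\mathcal Y$ has codimension at least $\operatorname{codim}\mathcal Y$. This improves (4.2) by $\dim\operatorname{coker}\mathrm{res}=kk'$.

Now filter a given triple from the top. Choose a simple quotient $U$ and remove the largest quotient $U^{k_1}$, then the largest quotient $U^{k_2}$ of the kernel, and so on. When no map to $U$ remains, choose another simple quotient. There are finitely many possibilities for the choices, exponents and intermediate vectors, so we may fix them.

The first terms in (4.2) add up to $\alpha^2/2$. If $p(\beta)\ge1$, the remaining terms of one run $k_1,\dots,k_s$ add up to
$$\sum k_tk_{t+1}-p(\beta)\sum k_t^2\le-p(\beta).$$
If $p(\beta)=0$, they add up to zero. Every $U_j$ has at least one run, which proves the bound. ∎

*Proof of sufficiency in Theorem 1.1.* By Propositions 2.2 and 2.4(c), we may assume that $\alpha\in\Sigma_\xi\cap\mathcal F$. Lemma 2.1 gives lifts with $\tilde\xi^\alpha=1$. Since $R_{\tilde\xi}\subset R_\xi$, we have $\alpha\in\Sigma_{\tilde\xi}$. Proposition 3.2 gives a Fuchsian matrix, and hence a triple with datum $(\xi,\alpha)$.

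Consider reducible triples whose distinct composition factors have vectors $\beta_j$. These lie in $R_\xi$, so Lemma 4.1 gives $\sum p(\beta_j)<p(\alpha)$. By Lemma 4.3, the isomorphism class of the $j$-th factor depends on at most $2p(\beta_j)$ parameters. By Proposition 4.4, these triples form a family of dimension at most
$$\alpha^2/2+\sum p(\beta_j)<\alpha^2+1.$$
There are finitely many such families, so Lemma 4.3 shows that a general triple is simple. The same count applies to every $\alpha\in\Sigma_\xi$ with $m\ge1$ and gives $2p(\alpha)$ parameters. ∎

## 5 Reduction to two exceptional cases

The following cases have counterparts for quivers [5]. We derive them by an index argument familiar from K3 surfaces [18].

**Proposition 5.1.** *Let $(\xi,\alpha)$ be the datum of a simple frame with $\alpha\notin\Sigma_\xi$. After admissible reflections, there are a primitive balanced vector $\delta$ and an integer $r\ge2$ such that one of the following holds.*

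*(I) $\alpha=r\gamma$, where $\gamma=l\delta$ and $l$ is the order of $\xi^\delta$.*

*(II) $\alpha=r\gamma+\varepsilon_{i,w_i}$, where $\gamma=\delta$, $\xi^\delta=1$, $c_i=1$ and $\xi_{i,w_i}=\xi_{i,w_i+1}$.*

*Proof.* By Proposition 2.4(a), we may assume that $\alpha\in\mathcal F$. Write $\alpha=\sum_{t=1}^s\beta_t$ in $R_\xi$ with $s\ge2$ and $p(\alpha)\le\sum p(\beta_t)$. If $\alpha^2=0$, then $\alpha$ is a multiple of some $\delta$, and some $\beta_t$ is a smaller multiple of $\delta$. This gives (I).

Let $\alpha^2>0$. The identity
$$p(\alpha)-\sum p(\beta_t)=1-s+\tfrac12\sum\beta_t\cdot(\alpha-\beta_t)$$
gives a summand $\beta$ with $u=\beta\cdot\beta'\le1$, where $\beta'=\alpha-\beta$. Proposition 2.4(b) gives $\beta^2,\beta'^2\ge-u$. The signature gives $\beta^2\beta'^2\le u^2$, with equality only for proportional vectors. If $u\le0$, both vectors would be positive multiples of $\alpha$, forcing $u>0$. So $u=1$, and by evenness one of the two squares is zero. Thus there is a vector $\gamma$ with
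$$\gamma\in\mathbb NR_\xi,\qquad\gamma^2=0,\qquad\alpha\cdot\gamma=1.\tag{5.1}$$

Choose $\gamma$ of least height, allowing admissible reflections of $(\xi,\alpha)$. Suppose that $\gamma\cdot\varepsilon<0$. By minimality, $\varepsilon$ is not admissible. Some summand $\beta\in R_\xi$ of $\gamma$ has $\beta\cdot\varepsilon<0$, so it equals $\varepsilon$ or $s_\varepsilon\beta+k\varepsilon$ with $s_\varepsilon\beta\in R_\xi$. Hence $\gamma'=\gamma-\varepsilon$ lies in $\mathbb NR_\xi$. It is nonzero, with $\gamma'^2\ge0$ and $0\le\alpha\cdot\gamma'\le1$. By the signature it satisfies (5.1), a contradiction.

Therefore $\gamma$ is balanced and primitive, and we call it $\delta$. By (3.2),
$$1=\alpha\cdot\delta=\sum_ic_i\sum_{j>w_i}m_{ij}.$$
So exactly one inner sum is nonzero. It equals $1$, and the corresponding $c_i$ is $1$.

Next lower $\alpha$ by admissible reflections fixing $\delta$, until $\alpha\cdot\varepsilon\ge0$ for every simple root orthogonal to $\delta$. Then $m_{i,w_i+1}=1$, so $\alpha=\alpha_0+\varepsilon_{i,w_i}$ with $\alpha_0$ supported on the support $K$ of $\delta$.

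Since $\alpha\cdot\delta=1$, the product of $\alpha$ with the vertices of $K$ is $1$ at one extending vertex $v_0$ and zero elsewhere. The same holds for $\varepsilon_{i,w_i}$, with the extending vertex $v_1=\varepsilon_{i,w_i-1}$. If $v_0\ne v_1$, then $\alpha_0$ modulo $\delta$ is the minuscule weight at $v_1$ of the finite diagram $K\setminus\{v_0\}$. But a minuscule weight is not in the root lattice. So $v_0=v_1$ and $\alpha_0=r\delta$. Finally, $\alpha^2=2r-2>0$ and $\xi^\alpha=\xi^\delta=1$ give (II). ∎

In case (II) we may take $i=1$, using the swap and the exchange of $F_1$ with $F_2$.

## 6 $q$-Heun operators and the exceptional cases

Let $\gamma$ be balanced, and let $\xi$ be over $\mathbb C^*$ with $\xi^\gamma=1$. Put $f_i(z)=\prod_{j\le w_i}(z-\xi_{ij})$. In the algebra generated by $x^{\pm1},T^{\pm1}$ with $Tx=qxT$, set
$$B_1=x^{-1}f_1(T),\qquad B_2=xf_2(qT),\qquad B_3=f_3(x)T,\qquad B_4=T^{-1}f_4(x).$$

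**Proposition 6.1.** *For every $q\in\mathbb C^*$, including $q=1$, there is a nonconstant operator*
$$H=\sum_{j=-c_1}^{c_2}\ \sum_{k=-c_4}^{c_3}h_{jk}x^jT^k$$
*with the following property for all $j\ge1$. Its parts of degree $-j$ and $j$ in $x$ lie in $B_1^j\mathbb C[T^{\pm1}]$ and $B_2^j\mathbb C[T^{\pm1}]$. Its parts of degree $j$ and $-j$ in $T$ lie in $\mathbb C[x^{\pm1}]B_3^j$ and $\mathbb C[x^{\pm1}]B_4^j$.*

*Proof.* The four extreme parts must be
$$a_1B_1^{c_1}T^{-c_4},\quad a_2B_2^{c_2}T^{-c_4},\quad a_3x^{-c_1}B_3^{c_3},\quad a_4x^{-c_1}B_4^{c_4}.$$
Put $\kappa_i=f_i(0)^{c_i}$. These parts agree at the four corners when
$$a_1\kappa_1=a_4\kappa_4,\qquad a_1q^{-m_0(c_1-1)/2}=a_3\kappa_3,$$
$$a_2q^{m_0(c_2+1)/2}=a_3q^{n_0(c_3-1)/2},\qquad a_2\kappa_2=a_4q^{-n_0(c_4+1)/2}.$$
By (3.2), the powers of $q$ cancel in the solvability condition. That condition is $\kappa_1\kappa_3=\kappa_2\kappa_4$, which is $\xi^\gamma=1$.

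With the interior coefficients, we have $(m_0-1)(n_0-1)+1$ unknowns. The remaining divisibility requirements impose at most $\sum_iw_i\binom{c_i}2=m_0n_0-m_0-n_0$ linear conditions. The solution space therefore has dimension at least two. ∎

For $\gamma=\delta$ and $(w_i)=(2,2,2,2)$, $(2,1,3,3)$, $(1,1,4,4)$, the $q$-Heun operator $A^{\langle4\rangle}$ and its variants $A^{\langle3\rangle}$, $A^{\langle2\rangle}$ of [22] have this form. Similar divisibility conditions characterize the quantum curves of [13].

Suppose now that a simple triple of type (I) or (II) exists. Apply Lemma 2.1 to $\gamma$ and drop the tildes. Then $\xi^\gamma=\xi^\alpha=1$ in $\mathbb C^*$.

**Proposition 6.2.** *There is a Fuchsian matrix with datum $(\xi,\alpha)$ and no nontrivial constant invariant subspace.*

*Proof.* Pull the triple back to $\mathbb C^*$. Define a bundle $W$ by taking $F_2$ at the points $q^k\xi_{ij}$ with $i=3,4$ and $k\le0$, and $F_1$ elsewhere. Extend it over $0$ and $\infty$ using constant multipliers with eigenvalues $\xi_{1j}$ and $\xi_{2j}$.

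By GAGA, $W$ is algebraic on $\mathbb P^1$, and the deck transformation is a rational map $A(x):W_x\dashrightarrow W_{qx}$. In local bases it has datum $(\xi,\alpha)$. The resulting system has the given triple, so it and its dual are irreducible. Taking determinants gives $q^{\deg W}=\xi^\alpha=1$. It suffices to prove that $W$ is trivial.

Put $V=W^\vee(-\infty)$, so that $\chi(V)=0$. Let $T$ act on its rational sections and adeles by $(Tu)(x)=u(qx)A(x)$. The datum gives the following facts about the completed stalks $\hat V_a$.

- $B_3$ and $B_4$ preserve $\prod_{a\in\mathbb C^*}\hat V_a$, because $f_3A$ and $f_4A^{-1}$ are holomorphic on $\mathbb C^*$.
- $T^{\pm1}$ preserve $\hat V_0$ and $\hat V_\infty$, and $B_2$ preserves $\hat V_\infty$.
- In case (I), $B_1$ preserves $\hat V_0$. In case (II), $f_1(A(0))$ has rank one.

Enlarge $V$ at $0$ to a bundle $V'$ with $\hat V_0'=\hat V_0+B_1\hat V_0$. Then $\chi(V')\le1$. Since $c_1=1$ in case (II), in both cases $H$ maps the integral adeles of $V$ into those of $V'$. Thus $\lambda H+\mu$ induces maps $H^i(V)\to H^i(V')$.

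For $(\lambda,\mu)\ne(0,0)$, this operator is nonzero and has order at most $m_0<m$. A nonzero rational section killed by it would generate a proper submodule. So it is injective on $H^0$.

Under the pairing $\sum\operatorname{Res}\langle u,v\rangle\,dx/x$ of Serre duality, the transpose of $T$ is $v(x)\mapsto A(x/q)v(x/q)$ on rational sections of $W$. The same argument shows that the transpose of $\lambda H+\mu$ is injective. So $\lambda H+\mu$ is surjective on $H^1$.

If every member of a pencil of linear maps from a nonzero space is injective, the target has strictly larger dimension. Suppose that $k=h^0(V)=h^1(V)>0$. Then $h^0(V')\ge k+1$, so $h^1(V')\ge k>0$. The transposed pencil now gives $h^1(V)>h^1(V')\ge k$, which is absurd. Hence $V=\mathcal O(-1)^m$, and $W$ is trivial. ∎

By realization theory [4], this matrix can be written as
$$A(x)=g_2\bigl(1-a(x-g_3)^{-1}g_3b\bigr),\qquad g_1=g_2(1+ab),\quad g_4=g_3(1+ba).$$
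Here $a$ is $m\times n$, $b$ is $n\times m$, the columns of the matrices $g_3^jb$ span $\mathbb C^n$, and $g_i$ has Jordan type $J_i$. These are multiplicative preprojective relations, and the next computation follows the smoothness argument of [9].

**Lemma 6.3.** *Every nearby quadruple with $\det g_1\det g_3=\det g_2\det g_4$ arises, up to separate conjugations, from a nearby $(g_2,g_3,a,b)$.*

*Proof.* We show that the map, including conjugations, is a submersion onto this hypersurface. Suppose that $\sum\operatorname{tr}(Z_i\,dg_i\,g_i^{-1})$ annihilates its differential. The conjugations show that $Z_i$ commutes with $g_i$. Varying $g_2$ and $g_3$ gives $Z_2=-Z_1$ and $Z_4=-Z_3$. Varying $a$ and $b$ gives $bZ_1=Z_3b$ and $Z_1a=aZ_3$.

So $Z_1$ commutes with $A(x)$ and is scalar. By the spanning property, $Z_3$ is the same scalar. The covector is therefore conormal to the hypersurface. ∎

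*Proof of necessity in Theorem 1.1.* Each $g_i$ is block triangular with scalar diagonal blocks $\xi_{ij}$ of sizes $m_{ij}$. Using Lemma 6.3, perturb these scalars. Keep $\xi^\delta$ fixed, and in case (II) keep $\xi_{1,w_1}=\xi_{1,w_1+1}$. The matrix still has no nontrivial constant invariant subspace. We have $f_i(g_i)=0$, except that $f_1(g_1)$ has rank one in case (II).

Let $X$ be the surface of Section 3 for the sequences truncated to lengths $w_i$. Since $\delta$ is primitive, a general perturbation makes their entries distinct, and makes $\xi^\beta=1$ hold only for $\beta\in\mathbb Z\gamma$. The complement of $Q$ is covered by the four affine charts with rings
$$\mathbb C[x,y^{\pm1},f_1(y)/x],\quad\mathbb C[x^{-1},y^{\pm1},xf_2(y)],\quad\mathbb C[x^{\pm1},y^{-1},f_3(x)y],\quad\mathbb C[x^{\pm1},y,f_4(x)/y].$$
Let $\eta(x,y)$ be given by Proposition 6.1 with $q=1$ and $T=y$. It is regular on these charts, so by Lemma 3.1 it is a morphism with polar divisor $\sum c_iQ_i$. Its finite fibres have class $\gamma$, and they are integral by the choice of $\xi$. The matrix $\hat\eta(x)=\eta(x,A(x))$ commutes with $A(x)$.

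We will use the following fact: a subsheaf of $V=\mathcal O(-1)^m$ has $\chi\le0$, with equality only if it is given by a constant subspace.

*Case (I).* The matrix $\hat\eta$ is holomorphic on $\mathbb P^1$. It is therefore constant, and so equals a scalar $\lambda$. The fibre $C=\eta^{-1}(\lambda)$ is an integral Gorenstein curve of arithmetic genus one, of degree $m_0$ over the $x$-line. Locally over that line, $C$ lies in one of the four charts, whose generators are holomorphic when $y=A(x)$. Hence $V=x_*F$ for a torsion-free sheaf $F$ of rank $r$ on $C$ with $H^0(F)=H^1(F)=0$.

We argue as Atiyah does [3]. For a smooth point $o\in C$, the space $H^0(F(o))$ maps isomorphically onto the fibre at $o$. So $\mathcal O_C^r\to F(o)$ is injective, with cokernel of length $r$. Take the preimage of a skyscraper subsheaf $\mathbb C_z$ of this cokernel. Since $\operatorname{Ext}^1(\mathbb C_z,\mathcal O_C)$ is one-dimensional, the preimage is $S\oplus\mathcal O_C^{r-1}$, where $S$ has rank one and $\chi(S)=1$.

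Then $x_*S(-o)\subset V$ is $A$-invariant, has rank $m_0<m$, and has $\chi=0$. It is a constant invariant subspace, a contradiction.

*Case (II).* Now $\hat\eta=x^{-1}R+R_0$ with constant matrices $R,R_0$. The matrix $R$ is a nonzero multiple of $f_1(g_1)g_1^{-c_4}$, so it has rank one. Thus $\det(z-\hat\eta)=u(z)+x^{-1}v(z)$ for polynomials $u,v$.

Suppose that $u$ and $v$ have no common root. Then $\mathbb C(x)[\hat\eta]=\mathbb C(\hat\eta)$ is a field of degree $m$ over $\mathbb C(x)$, and so equals $\mathbb C(x)[A]$. The curve
$$\det(x-g_3)\det(y-A(x))=0$$
has no vertical component, because $g_3$ and $g_4$ have no common eigenvalue. It is therefore integral. The function $\eta$ maps its strict transform finitely and birationally, hence isomorphically, onto $\mathbb P^1$.

On the $i$-th boundary line, its equation restricts to the characteristic polynomial of $g_i$, up to a constant. So its multiplicities at the blown-up points are at most $rc_i$. By (3.2), the strict transform has arithmetic genus at least
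$$(m-1)(n-1)-\sum_iw_i\binom{rc_i}2=1,$$
which is impossible for $\mathbb P^1$.

So $u$ and $v$ have a common root $\lambda$. Then $\hat\eta-\lambda$ is a nonzero singular map from $V$ to $V'=V+x^{-1}RV$, and $V'/V$ has length one. Its kernel is $A$-invariant, so it has $\chi\le-1$. Its image $I$ therefore has $\chi(I)\ge1$, and $\chi(I\cap V)\ge0$. Thus $I\cap V$ is a nontrivial constant invariant subspace, again a contradiction.

Both cases of Proposition 5.1 are excluded, which proves the theorem. ∎

*Proof of Corollary 1.2.* If $\alpha$ is imaginary, Theorem 1.1 gives a family of positive dimension. Suppose that $\alpha^2=-2$ and that $M,M'$ are simple with vector $\alpha$. Lemma 4.2 gives $\hom(M,M')+\hom(M',M)\ge2$, so $M\cong M'$. The reduction to rank one is Proposition 2.4(a). ∎

## 7 Concluding remarks

Theorem 1.1 reduces the existence of an irreducible Fuchsian $q$-difference system to a finite test on its local datum. Several questions remain.

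We defined the reflection at $\rho$ on monodromy data. We expect it to agree with the $q$-middle convolution, and hence with the Jackson integral transformations of [22], but we have neither proved nor used this.

We have not shown that the moduli spaces are connected. We have also not treated irregular singularities at $0$ and $\infty$, or elliptic difference equations. In the elliptic case, the Ruijsenaars–van Diejen operator is the natural candidate for the role of $H$.
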